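\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\bd}{\mathbf{d}}

\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\cg}{cov.gon}
\DeclareMathOperator{\cd}{cov.deg}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
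\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{setup}[thm]{Set-up}
\newtheorem*{claim}{Claim}

\begin{document}

\title{Optimal bounds for measures of irrationality on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\allowdisplaybreaks
\thispagestyle{empty}

In this paper we determine, for every dimension and every multidegree, the smallest covering gonality that occurs among smooth complete intersections.

Let $X$ be a complex projective variety of dimension $n$. Its \textit{degree of irrationality} and its \textit{covering gonality} are
\[ \irr(X) = \min \{ \deg \varphi \mid \varphi \colon X \dashrightarrow \P^{n} \text{ is dominant} \}, \]
\[ \cg(X) = \min \{ c \mid \text{a general point of $X$ lies on an irreducible curve of gonality } c \}. \]
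Both equal the gonality when $n=1$, and one always has $\irr(X) \geq \cg(X)$.

Suppose that $X \subset \P^{n+r}$ is a smooth complete intersection of type $\bd = (d_{1}, \ldots, d_{r})$, where $2 \leq d_{1} \leq \cdots \leq d_{r}$. In two extreme cases there are well-known bounds which need no genericity assumption. For curves, Lazarsfeld \cite[Exercise 4.12]{Laz97} showed that $\gon(X) \geq (d_{1}-1)d_{2} \cdots d_{r}$. For hypersurfaces, Bastianelli, De Poi, Ein, Lazarsfeld, and Ullery \cite{BDELU} showed that $\cg(X) \geq d_{1}-n$. They asked for bounds which are multiplicative in the degrees when $n$ and $r$ are arbitrary \cite[Problem 4.1]{BDELU}.

Progress on this problem has concerned general or very general $X$. Building on work of Stapleton \cite{Stapleton}, Chen \cite{Chen} treated very general complete intersections of large degrees in two cases. He obtained $\cg(X) \geq \frac{2}{3(n+1)^{2}} d_{1}d_{2}$ in codimension two, and $\cg(X) \geq B(r)\, d_{1} \cdots d_{r}$ for surfaces, with a small constant $B(r)>0$. Levinson, Stapleton, and Ullery \cite{LSU} found the asymptotics of $\irr(X)$ for very unbalanced degrees. Chen, Church, and Zhao \cite[Theorem B]{CCZ} then solved the problem for general $X$ with all $d_{i} \geq n$, by proving that
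\begin{equation}\label{eq:CCZ}
\cg(X) \geq \big(d_{1} - 2(n+1)\sqrt{d_{1}}\big)(d_{2}-n+1) \cdots (d_{r}-n+1) + 1.
\end{equation}

To state our results, fix an integer $j \geq 0$. Subtract $1$ from the first entry of $\bd$ which exceeds $1$, and do this $j$ times in all, stopping if every entry has become $1$. The resulting sequence has the form
\begin{equation}\label{eq:e}
(e_{1}, \ldots, e_{r}) = (1, \ldots, 1, \, d_{u}-b, \, d_{u+1}, \ldots, d_{r}), \qquad 0 \leq b < d_{u},
\end{equation}
and we set $M_{j}(\bd) \coloneqq e_{1} \cdots e_{r}$.

\begin{Lthm}\label{thm:A}
Let $X \subset \P^{n+r}_{\C}$ be any complete intersection of type $\bd$ and dimension $n \geq 1$ which is smooth, or has at worst canonical singularities. Then
\[ \irr(X) \geq \cg(X) \geq M_{n}(\bd). \]
In particular, $\cg(X) \geq (d_{1}-n)\,d_{2} \cdots d_{r}$.

The bound is optimal for every $n$ and every $\bd$. There is a smooth $X$ with $\cg(X) = M_{n}(\bd)$, and there is an $X$ with canonical singularities and $\irr(X) = M_{n}(\bd)$.
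\end{Lthm}

\noindent For $n=1$ and for $r=1$ we recover the bounds of \cite{Laz97} and \cite{BDELU}. The degrees may be small compared with $n$. For instance, the least covering gonality of a smooth $n$-dimensional intersection of $r \geq n$ quadrics is exactly $2^{r-n}$. Each step in the definition of $M_{n}(\bd)$ at most halves the product, so $\cg(X) \geq 2^{-n} \deg X$ in all cases.

Theorem~\ref{thm:A} strengthens both theorems of \cite{Chen}, as well as \eqref{eq:CCZ}. When all degrees equal $d$, it lowers the error term in \eqref{eq:CCZ} from order $d^{r-1/2}$ to $nd^{r-1}$. We note that the degrees are not ordered in \cite{CCZ}, and for very unbalanced $\bd$ a permuted form of \eqref{eq:CCZ} can exceed $M_{n}(\bd)$. By the second half of the theorem, such a bound cannot hold for all smooth $X$.

The lower bound is a case of our second theorem, which allows arbitrary singularities and does not require $X$ to be a complete intersection. It also bounds the \textit{covering degree} $\cd(X)$, the least degree of a curve on $X$ through a general point.

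\begin{Lthm}\label{thm:B}
Let $X \subset \P^{n+r}_{\C}$ be an irreducible component of dimension $n \geq 1$ of an intersection of $r$ hypersurfaces of degrees $\bd$, and assume that this intersection is generically reduced along $X$. Let $H$ be the hyperplane class on a resolution $\widetilde{X}$ of $X$. Let $j \geq 1$, and suppose that
\[ H^{0}\big(\widetilde{X}, K_{\widetilde{X}} - mH\big) \neq 0 \qquad \text{for} \qquad m = \sum_{i=1}^{r}(d_{i}-1) - j - 1. \]
Then $\cg(X) \geq M_{j}(\bd)$ and $\cd(X) \geq M_{j-1}(\bd)$.
\end{Lthm}

\noindent Thus every complete intersection with canonical singularities has $\cd(X) \geq M_{n-1}(\bd)$, and this too is optimal (Example~\ref{ex:singular}).

In \S 1, we reduce both theorems to a statement of Cayley--Bacharach type, Theorem~\ref{thm:points}, and construct the extremal examples. In \S 2, we gather some facts about singularities of pairs and about subvarieties of affine space. In \S 3, we set up a minimization problem for filtrations of the polynomial ring, and in \S 4 we study the centers of its solution. Theorem~\ref{thm:points} is proved in \S 5. The ground field is always $\C$.

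\section{Reduction step}

If a variety is defined over a countable algebraically closed field $K_{0} \subset \C$, we call a complex point \textit{generic} if it lies on no proper subvariety defined over $K_{0}$. Generic points are dense in the Euclidean topology, and $\Aut(\C/K_{0})$ permutes them transitively. A generic fiber of a pencil on a moving curve will lead us to the following situation.

\begin{setup}\label{setup}
Let $F_{1}, \ldots, F_{r}$ be forms of degrees $2 \leq d_{1} \leq \cdots \leq d_{r}$ on $\P^{N}$, with common zero scheme $V$. Let $Z \subset V$ be a set of $k$ points such that:
\begin{enumerate}[(i)]
\item $V$ is smooth of codimension $r$ at each point of $Z$;
\item some group $\Gamma$ of field automorphisms of $\C$ fixes the coefficients of the $F_{i}$ and permutes $Z$ transitively;
\item every irreducible curve in $V$ which meets $Z$ has degree at least $k$.
\end{enumerate}
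\end{setup}

\begin{thm}\label{thm:points}
In Set-up~\ref{setup}, let $j \geq 0$ and $m \geq 0$ be integers with $m + j + 1 = \sum (d_{i}-1)$. If $Z$ fails to impose independent conditions on forms of degree $m$, then $k \geq M_{j}(\bd)$.
\end{thm}

\noindent We first deduce Theorem~\ref{thm:B}, using the trace of holomorphic forms as in \cite{LP, BDELU}.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We treat the two inequalities together. Put $\epsilon = 0$ and $k = \cg(X)$ for the first, and $\epsilon = 1$ and $k = \cd(X)$ for the second. If $m + \epsilon < 0$ then $M_{j-\epsilon}(\bd) = 1$, so assume $m+\epsilon \geq 0$.

Choose a covering family which computes $k$. It consists of a smooth projective family of irreducible curves $\cC \to T$ over a smooth variety of dimension $n-1$, and a dominant morphism $f \colon \cC \to \widetilde{X}$ which is birational onto its image on a general fiber. After an \'etale base change and after shrinking $T$, there is a finite $T$-morphism
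\[ \varphi \colon \cC \to T \times \P^{1} \]
of degree $k$. When $\epsilon = 1$ we define $\varphi$ by a general pencil of hyperplanes, so that $f^{\ast}H = \varphi^{\ast}\O_{\P^{1}}(1)$.

Let $\Omega$ be a nonzero section of $K_{\widetilde{X}} - mH$. For each form $G$ of degree $m+\epsilon$, the trace of $f^{\ast}(G\Omega)$ under $\varphi$ is a section of $K_{T \times \P^{1}} \otimes \O_{\P^{1}}(\epsilon)$. This bundle has negative degree on the fibers over $T$, so the trace is zero.

All of these data, including the $r$ given hypersurfaces, are defined over a countable algebraically closed field $K_{0}$. Let $y \in T \times \P^{1}$ be generic. Then $\varphi^{-1}(y)$ consists of $k$ generic points of $\cC$, and it maps bijectively to a set $Z$ of generic points of $X$. Along $\varphi^{-1}(y)$ the map $\varphi$ is \'etale and $f^{\ast}\Omega$ does not vanish. The vanishing of the trace at $y$ is therefore a nontrivial linear relation among the values on $Z$ of the forms of degree $m+\epsilon$.

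It remains to check Set-up~\ref{setup}. Condition (i) holds at generic points of $X$, and these lie on no other component of $V$. Two points of $\varphi^{-1}(y)$ differ by an automorphism of $\C$ over $K_{0}$, which necessarily fixes $y$. This gives (ii) with $\Gamma = \Aut(\C/K_{0}(y))$. Finally, a curve on $X$ through a generic point spreads out over $K_{0}$ to a covering family, so its degree is at least $\cd(X) \geq \cg(X)$. This gives (iii), and Theorem~\ref{thm:points} yields $k \geq M_{j-\epsilon}(\bd)$.
\end{proof}

Next we construct the extremal examples. The first uses lines of high contact to produce plane curves with a point of large multiplicity, an idea which appears for hypersurfaces in \cite{LP, BCFS}.

\begin{example}[Smooth complete intersections]\label{ex:smooth}
We find a smooth $X$ with $\cg(X) \leq M_{n}(\bd)$. If $\sum (d_{i}-1) \leq n$, every smooth $X$ is Fano, hence uniruled. Otherwise write
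\[ n = \sum_{i<u} (d_{i}-1) + b, \qquad 1 \leq b \leq d_{u}-1, \]
so that $M_{n}(\bd) = (d_{u}-b)d_{u+1} \cdots d_{r}$. Let $Y \subset \P^{n+u-1}$ be a smooth $n$-dimensional complete intersection of type $(d_{1}, \ldots, d_{u-1})$, and let $B \subset Y$ be a smooth divisor cut out by a form $G$ of degree $d_{u}$.

Fix $p \in B$. The lines through $p$ form a $\P^{n+u-2}$. Those which lie in $Y$, and on which $G$ vanishes to order at least $b$ at $p$, are defined by $\sum_{i<u} d_{i} + (b-1) = n+u-2$ equations. So such lines exist for every $p$. We claim that they cover $Y$. This is clear if $n = 1$. If $n \geq 2$, then $B$ is irreducible and $K_{B} = \O_{B}(d_{u}-1-b)$ is effective, so $B$ is not covered by lines. An irreducible family of our pointed lines whose marked points dominate $B$ thus sweeps out an irreducible variety strictly containing $B$, which must be $Y$.

The cyclic cover $X' = \{ y^{d_{u}} = G \}$ of $Y$ is a smooth complete intersection of type $(d_{1}, \ldots, d_{u})$ in $\P^{n+u}$. Over each of our lines lies a plane curve of degree $d_{u}$ with a point of multiplicity at least $b$. Projection from that point shows that each of its components has gonality at most $d_{u}-b$. Hence $\cg(X') \leq d_{u}-b$.

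Now intersect the cone over $X'$ in $\P^{n+r}$ with general hypersurfaces of degrees $d_{u+1}, \ldots, d_{r}$. The intersection $X$ misses the vertex $\P^{r-u-1}$, so it is smooth, and it is a finite cover of $X'$ of degree $d_{u+1} \cdots d_{r}$. Pulling back curves gives $\cg(X) \leq M_{n}(\bd)$.
\end{example}

\begin{example}[Canonical singularities]\label{ex:singular}
Let $j \in \{n-1, n\}$ be positive, let $e_{i}$ be as in \eqref{eq:e}, and put $a_{i} = d_{i}-e_{i}$. Then $\sum a_{i} \leq j$. Blow up a linear space $\Lambda \subset \P^{n+r}$ of codimension $j+1$, with exceptional divisor $E$. The systems $|d_{i}H - a_{i}E|$ are free and big, so general members meet in a smooth irreducible $n$-fold $\widetilde{X}$. Let $X \subset \P^{n+r}$ be the intersection of the corresponding hypersurfaces.

At least $r-j$ of the $a_{i}$ are zero, so $\dim (X \cap \Lambda) \leq n-1$. Hence $X$ is an integral complete intersection of type $\bd$, and $\nu \colon \widetilde{X} \to X$ is a resolution. By adjunction, a local generator of $\omega_{X}$ pulls back to a form with effective divisor $(j - \sum a_{i})E|_{\widetilde{X}}$. Thus $\nu_{\ast}\omega_{\widetilde{X}} = \omega_{X}$. As $X$ is Gorenstein, its singularities are rational, hence canonical \cite[Lemma 5.12, Corollary 5.24]{KM}.

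Projection from $\Lambda$ gives a map $\widetilde{X} \to \P^{j}$ whose general fiber is a complete intersection of type $(e_{1}, \ldots, e_{r})$ in $\P^{n+r-j}$. For $j = n$ we get $\irr(X) \leq M_{n}(\bd)$, and for $j = n-1$ we get $\cd(X) \leq M_{n-1}(\bd)$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We have $K_{X} = \O_{X}(m)$ with $m = \sum (d_{i}-1) - n - 1$. Since $X$ has canonical singularities, $K_{\widetilde{X}} - mH$ is effective. The lower bound is Theorem~\ref{thm:B} with $j = n$, and the two examples show that it is attained.
\end{proof}

\begin{remark}
Theorem~\ref{thm:points} fails without condition (iii), as one sees from $m+2$ points on a line in $V$. When $V$ is finite the condition is empty, and the theorem is a case of the Cayley--Bacharach conjecture of Eisenbud, Green, and Harris \cite{EGH}. A proof of their stronger conjecture on Hilbert functions in characteristic zero appears in the preprint \cite{OpenAIEGH}. We do not use it, and our application needs $\dim V > 0$.
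\end{remark}

Here is the idea of the proof of Theorem~\ref{thm:points}. As in \cite{Stapleton, Chen, CCZ}, we play a vanishing theorem against the degrees of curves. For $0 < \beta < 1$ we minimize an expression of the form
\[ A(v) + \log \sum_{i} \exp \Big( - \frac{\beta \deg f_{i} + v(f_{i})}{q} \Big), \]
where $v$ is a minimum of valuations whose centers pass through the points of $Z$, the $f_{i}$ form a basis of the polynomial ring, and $q$ is large. Let $G(\beta)$ be the minimum, suitably normalized. It is at most $N + \log k$, and it is close to $0$ when $\beta$ is close to $1$. The derivative $-G'(\beta)$ is the degree of a divisor having these centers as log canonical centers. If the centers have large dimension, we bound $G(\beta)$ from below directly. If they have small dimension, the equations $F_{i}$ and condition (iii) let us cut them down to $Z$, and Nadel vanishing bounds $-G'(\beta)$ from below. Together the two estimates give $G(0) \geq N + \log M_{j}(\bd)$.

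Minimizing an exponential sum over bases and valuations is the method of OpenAI's preprint on Fujita's freeness conjecture \cite{OpenAIFujita}, which deals with one point and sections of one degree. We also take from there the idea of comparing a first variation along the center with the Brunn--Minkowski inequality, after moving the point as Angehrn and Siu do \cite{AS}. The use of the summation formula to prove convexity, and so uniqueness of a minimizer, comes from K-stability \cite{XZ, BLXZ}. The new ingredients are the parameter $\beta$, the boundary built from the $F_{i}$, and the resulting dichotomy. No result of \cite{OpenAIFujita} is assumed.

\section{Singularities of pairs and numerical invariants of subvarieties}

From now on we are in Set-up~\ref{setup}. After a change of coordinates with rational coefficients, $Z$ lies in $\A^{N} = \{x_{0} \neq 0\}$. We view forms as functions on $\A^{N}$ by setting $x_{0} = 1$.

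By a \textit{valuation} we mean a quasi-monomial valuation with a center on $\A^{N}$, the trivial valuation included; see \cite[\S\S 3--5]{JM}. Centers are closed subvarieties, and $A(v)$ is the log discrepancy. We say that $v$ \textit{passes through} $x$ if its center contains $x$.

A \textit{boundary} is a formal sum $\Theta = \sum c_{i} \cdot \fa_{i}$ of nonzero ideals with real coefficients $c_{i} \geq 0$. Effective $\R$-divisors are examples. We put $v(\Theta) = \sum c_{i}v(\fa_{i})$. If $\fa_{i}$ is generated by polynomials of degree at most $a_{i}$, we say that $\Theta$ has degree at most $\sum c_{i}a_{i}$. Recall that $\Theta$ is \textit{log canonical} (lc) at $x$ if $v(\Theta) \leq A(v)$ for all $v$ through $x$. It is \textit{klt} at $x$ if the inequality is strict for nontrivial $v$, or equivalently if the multiplier ideal $\J(\Theta)$ is trivial at $x$. We use three standard facts.
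\begin{list}{$\diamond$}{}
\item \textit{Multiplicity bound} \cite[Proposition 9.5.13]{PAG}. If $v$ passes through $x$, then $v(f) \leq A(v) \mult_{x} f \leq A(v) \deg f$.
\item \textit{Semicontinuity} \cite[\S 9.5.D]{PAG}, \cite{DK}. Let the point $x$, the numbers $c_{i}$, and generators of bounded degree of the $\fa_{i}$ vary. Then being klt at $x$ is an open condition in the Euclidean topology.
\item \textit{Summation formula} (Takagi; see \cite[Corollary 2]{JowMiller}). For $\Theta = c' \cdot \fa$ and nonzero polynomials $g_{i}$,
\[ \J\big(c \cdot (g_{1}, \ldots, g_{l}) + \Theta\big) = \sum_{c_{1} + \cdots + c_{l} = c} \J\Big( \sum c_{i} \dv g_{i} + \Theta \Big). \]
\end{list}

\begin{lemma}\label{lem:convex}
Let $\Theta = c' \cdot \fa$ be klt at $x$, and let $D_{1}, \ldots, D_{l}$ be effective $\R$-divisors. Suppose that $\min_{i} v(D_{i}) + v(\Theta) \leq A(v)$ for all $v$ through $x$. Then $D + \Theta$ is lc at $x$ for some convex combination $D$ of the $D_{i}$.
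\end{lemma}

\begin{proof}
For small $\varepsilon > 0$, choose polynomials $g_{i}$ and $c > 0$ with $(1-2\varepsilon)D_{i} \leq c \dv g_{i} \leq (1-\varepsilon)D_{i}$. Then $c \cdot (g_{1}, \ldots, g_{l}) + \Theta$ is klt at $x$. One of the terms in the summation formula must be trivial at $x$, so $(1-2\varepsilon)D + \Theta$ is klt at $x$ for some convex combination $D$. Let $\varepsilon \to 0$ and pass to a convergent subsequence of these combinations.
\end{proof}

\begin{lemma}\label{lem:nadel}
Let $\ell$ be a positive integer, and let $\Theta$ be a boundary of degree less than $\ell$ which is lc at each point of $Z$. For each $z \in Z$, let $v_{z}$ be a valuation through $z$ with $v_{z}(\Theta) = A(v_{z})$, and let $W_{z}$ be its center.
\begin{enumerate}[(a)]
\item We have $\deg W_{z} \leq \ell^{N}$.
\item If $W_{z} = \{z\}$ for all $z$, then $Z$ imposes independent conditions on forms of degree $\ell - N - 1$.
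\end{enumerate}
\end{lemma}

\begin{proof}
Put $W = W_{z}$ in (a), where we may assume $W \neq \A^{N}$, and put $W = Z$ in (b). Let $U \supset Z$ be the open set where $\Theta$ is lc. For $0 < \varepsilon \ll \varepsilon' \ll 1$, the boundary $(1-\varepsilon)\Theta + \varepsilon' \cdot I_{W}$ has degree less than $\ell$, is klt on $U \setminus W$, and is not klt along $W$. Extend it to $\P^{N}$ by homogenizing generators, and let $\J$ be its multiplier ideal. Nadel vanishing \cite[\S 9.4.B]{PAG} gives $H^{i}(\P^{N}, \J(a)) = 0$ for $i > 0$ and $a \geq \ell - N - 1$.

In case (b) the points of $Z$ are isolated in the zero scheme of $\J$, and the vanishing of $H^{1}$ gives the claim. In case (a), $\J(\ell)$ is globally generated by Castelnuovo--Mumford regularity. The closure of $W$ is an irreducible component of its zero locus, so B\'ezout's theorem applies.
\end{proof}

Condition (iii) of Set-up~\ref{setup} is used only in the next lemma.

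\begin{lemma}\label{lem:bezout}
Let $W \subset \A^{N}$ be an irreducible subvariety of dimension $w \geq 1$. There are a subset $I \subset \{1, \ldots, r\}$ and a transcendence basis $\phi_{1}, \ldots, \phi_{w}$ of $\C(W)$, consisting of the $F_{i}$ with $i \in I$ and of coordinate functions, with the following properties. Put $\omega_{l} = d_{i}$ if $\phi_{l}$ is $F_{i}$, and $\omega_{l} = 1$ for the coordinate functions. Then:
\begin{enumerate}[(a)]
\item for each $i$, the function $F_{i}|_{W}$ is algebraic over $\C(\phi_{l} \mid \omega_{l} \geq d_{i})$;
\item $\#(Z \cap W) \leq \omega_{1} \cdots \omega_{w} \cdot \deg W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $I$ \textit{independent on $W$} if the $F_{i}|_{W}$ with $i \in I$ are algebraically independent. Let $c(W)$ be the largest value of $\prod_{i \in I} d_{i}$ over such sets. Choose $I$ attaining it, and complete it to a transcendence basis by coordinate functions. Then $\omega_{1} \cdots \omega_{w} = c(W)$.

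If $i \notin I$, then $F_{i}|_{W}$ is algebraic over the functions indexed by $I$, because $d_{i} \geq 2$. Take a minimal subset $I' \subset I$ with this property. Exchanging any $i' \in I'$ for $i$ keeps $I$ independent, so $d_{i'} \geq d_{i}$. This proves (a).

We show by induction on $\dim W \geq 0$ that the degrees of the irreducible components of $W \cap V$ add up to at most $c(W) \deg W$. This is clear if $W \subset V$. Otherwise pick $F_{i}$ not vanishing on $W$. The components $W'$ of $W \cap \{F_{i} = 0\}$ have total degree at most $d_{i} \deg W$. If $I'$ is independent on $W'$, then $i \notin I'$ and $I' \cup \{i\}$ is independent on $W$. Indeed, a relation on $W$ could be divided by a power of $F_{i}$ and then restricted to a nontrivial relation on $W'$. Hence $d_{i}\, c(W') \leq c(W)$, which completes the induction.

If every point of $Z \cap W$ is isolated in $W \cap V$, part (b) follows. Otherwise some positive-dimensional component of $W \cap V$ contains a point of $Z$. Slicing it by hyperplanes through that point and applying (iii), we see that its degree is at least $k$. Again (b) follows.
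\end{proof}

Finally we record two estimates for lattice points. Given positive weights $\omega = (\omega_{1}, \ldots, \omega_{w})$ and a finite set $L \subset \N^{w}$, put
\[ |\omega| = \omega_{1} + \cdots + \omega_{w}, \qquad \rho(L) = \big( w! \, \omega_{1} \cdots \omega_{w} \cdot \# L \big)^{1/w}. \]

\begin{lemma}\label{lem:lattice}
For nonempty finite sets $L, B \subset \N^{w}$,
\[ \rho\big(L + B + \{0,1\}^{w}\big) \geq \rho(L) + \rho(B) \qquad \text{and} \qquad \frac{1}{\# L}\sum_{\gamma \in L} \langle \omega, \gamma \rangle \geq \frac{w}{w+1}\rho(L) - \frac{|\omega|}{2}. \]
\end{lemma}

\begin{proof}
The first is the Brunn--Minkowski inequality for $L + [0,1]^{w}$ and $B + [0,1]^{w}$. For the second, note that $L + [0,1]^{w}$ has the same volume as the simplex $\{ y \in \R_{\geq 0}^{w} \mid \langle \omega, y \rangle \leq \rho(L) \}$. So the mean of $\langle \omega, y \rangle$ over the former is at least its mean $\frac{w}{w+1}\rho(L)$ over the latter.
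\end{proof}

\section{A minimization problem}

Fix $0 < \beta_{0} < 1$ and write $|\bd| = \sum d_{i}$. We work with a large integer $q$ and with real parameters
\[ \beta_{0} \leq \beta \leq 1, \qquad 0 \leq \tau \leq |\bd| - 1. \]
The symbols $o(1)$ and $O(1)$ refer to $q \to \infty$. They are uniform in $\beta$, in $\tau$, and in all valuations and bases that occur. We will truncate sums in degree $q^{2}$, and the errors are controlled by
\begin{equation}\label{eq:tail}
\sum_{a > q^{2}/2} a^{c} \exp(-\beta a/q) = o(1) \qquad \text{for each fixed } c.
\end{equation}

Let $S_{a}$ be the space of forms of degree $a$. A \textit{basis} will mean a homogeneous basis $f_{0} = 1, f_{1}, f_{2}, \ldots$ of $\bigoplus_{a \leq q^{2}} S_{a}$. A basis and real numbers $\lambda_{i}$ determine a \textit{weight function} on the nonzero forms of degree at most $q^{2}$, by the rule
\[ \lambda\Big(\sum c_{i}f_{i}\Big) = \min \{ \lambda_{i} \mid c_{i} \neq 0 \}. \]
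We say that the basis is \textit{adapted} to $\lambda$. A weight function is the same as a real filtration of each $S_{a}$. Any two filtrations of a vector space have a common adapted basis. Also, every weight function has an adapted basis which is orthonormal for fixed Hermitian metrics on the $S_{a}$, and such bases form a compact set.

The sum
\[ \E_{\beta}(\lambda) \coloneqq \frac{\beta}{q^{N+1}} \sum_{i} \exp\Big( -\frac{\beta \deg f_{i}}{q} - \lambda_{i} \Big) \]
does not depend on the adapted basis, and it decreases when $\lambda$ increases. Let $p = (p_{i})$ be the probability vector proportional to its terms, and put
\begin{equation}\label{eq:s}
s_{\beta}(\lambda) \coloneqq -\frac{\partial}{\partial \beta} \log \E_{\beta}(\lambda) = \frac{1}{q}\sum_{i} p_{i} \deg f_{i} - \frac{1}{\beta}.
\end{equation}
For any probability vector $\pi$ we write $D_{\pi} = \frac{1}{q}\sum \pi_{i} \dv f_{i}$ and $\langle \pi, \lambda \rangle = \sum \pi_{i}\lambda_{i}$.

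Let $x \in \A^{N}$ be a point at which $dF_{1}, \ldots, dF_{r}$ are independent. With $c = d_{1} \cdots d_{r}$, define the boundary
\[ \fb_{x} = \frac{1}{c} \cdot \big( (F_{i} - F_{i}(x))^{c/d_{i}} \bigm| 1 \leq i \leq r \big), \qquad \text{so that} \qquad v(\fb_{x}) = \min_{i} \frac{v(F_{i} - F_{i}(x))}{d_{i}}. \]
It has degree at most $1$. The functions $F_{i} - F_{i}(x)$ are part of a coordinate system at $x$, so $A(v) \geq |\bd| \cdot v(\fb_{x})$ for $v$ through $x$. Hence
\begin{equation}\label{eq:klt}
A_{\tau, x}(v) \coloneqq A(v) - \tau v(\fb_{x}) \geq A(v)/|\bd|,
\end{equation}
and $\tau \fb_{x}$ is klt at $x$. For $x \in Z$ these objects do not depend on $x$, and we write $\fb$ and $A_{\tau}$. Define
\begin{equation}\label{eq:mu}
\mu_{\tau, x}(\lambda) \coloneqq \inf_{v \text{ through } x} \Big( A_{\tau, x}(v) + \max_{f} \big( \lambda(f) - v(f)/q \big) \Big).
\end{equation}
Here $f$ runs over the nonzero forms of degree at most $q^{2}$. The maximum is attained on any adapted basis.

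\begin{lemma}\label{lem:mu}
\leavevmode
\begin{enumerate}[(a)]
\item The infimum in \eqref{eq:mu} is attained.
\item Fix a basis adapted to $\lambda$. Let $P_{x}$ be the compact convex set of probability vectors $\pi$ such that $D_{\pi} + \tau\fb_{x}$ is lc at $x$. Then $\mu_{\tau,x}(\lambda) = \max_{\pi \in P_{x}} \langle \pi, \lambda \rangle$.
\item The number $\mu_{\tau,x}(\lambda)$ is a lower semicontinuous function of $\big(\tau, x, (f_{i}), (\lambda_{i})\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\mu = \mu_{\tau,x}(\lambda)$.

(a) Take a log resolution of $\fb_{x}$ and of an adapted basis. Replace $v$ by the monomial valuation on this model which has the same values on the components of the normal crossing divisor. This preserves $v(f_{i})$ and $v(\fb_{x})$, does not increase $A(v)$, and can only enlarge the center. So we are minimizing a continuous function on finitely many closed cones. By \eqref{eq:klt} it is at least $\lambda_{0} + A(v)/|\bd|$, so the minimum exists.

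(b) If $\pi \in P_{x}$ and $v$ passes through $x$, then
\[ \langle \pi, \lambda \rangle \leq v(D_{\pi}) + \max_{i}\big(\lambda_{i} - v(f_{i})/q\big) \qquad \text{and} \qquad v(D_{\pi}) \leq A_{\tau,x}(v). \]
Thus $\langle \pi, \lambda \rangle \leq \mu$. Conversely, let $\Pi$ be the polytope of probability vectors with $\langle \pi, \lambda \rangle \geq \mu$, and let $v$ pass through $x$. We claim that $v(D_{\pi}) \leq A_{\tau,x}(v)$ for some $\pi \in \Pi$. If not, the convex hull of the points $\big(\lambda_{i} - \mu, \, A_{\tau,x}(v) - v(f_{i})/q\big)$ misses the closed first quadrant of $\R^{2}$. Separating the two sets, we find $c \geq 0$ such that
\[ \lambda_{i} - \mu + c\big(A_{\tau,x}(v) - v(f_{i})/q\big) < 0 \qquad \text{for all } i. \]
This contradicts \eqref{eq:mu} for the valuation $cv$. The claim follows, and we may take $\pi$ to be a vertex of $\Pi$. Lemma~\ref{lem:convex}, applied to the divisors given by the vertices, shows that $\Pi$ meets $P_{x}$.

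(c) Mixing a vector of $P_{x}$ with the vector concentrated at $f_{0} = 1$ makes $D_{\pi} + \tau\fb_{x}$ klt at $x$. So $\mu$ is the supremum of $\langle \pi, \lambda \rangle$ over the vectors with this property, and we conclude by semicontinuity.
\end{proof}

The function to be minimized is
\[ \Phi_{\beta,\tau}(\lambda) \coloneqq \max_{z \in Z} \mu_{\tau,z}(\lambda) + \log \E_{\beta}(\lambda). \]
It does not change if a constant is added to $\lambda$, and it is non-increasing in $\tau$.

\begin{proposition}\label{prop:minimizer}
Fix $q$ and $\beta$.
\begin{enumerate}[(a)]
\item The function $\Phi_{\beta,\tau}$ has a unique minimizer $\lambda^{\tau}$ with $\lambda^{\tau}(1) = 0$. The number $s_{\beta}(\lambda^{\tau})$ depends continuously on $\tau$.
\item There are valuations $v_{z}$ through the points $z \in Z$, conjugate to each other under $\Gamma$, such that
\[ \lambda^{\tau} = \min_{z \in Z} v_{z}/q \qquad \text{and} \qquad \Phi_{\beta,\tau}(\lambda^{\tau}) = A_{\tau}(v_{z}) + \log \E_{\beta}(\lambda^{\tau}). \]
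\item There is an effective $\R$-divisor $D$ on $\A^{N}$ of degree $s_{\beta}(\lambda^{\tau}) + o(1)$ such that, for every $z \in Z$, the boundary $D + \tau\fb$ is lc at $z$ and $v_{z}(D + \tau\fb) = A(v_{z})$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Normalize so that $\lambda_{0} = 0$, and put $c = 1/(q|\bd|)$. By \eqref{eq:klt} and the multiplicity bound, the vector with mass $c$ at $f_{i}$ and mass $1-c$ at $f_{0}$ lies in $P_{z}$. Therefore
\[ \Phi_{\beta,\tau}(\lambda) \geq c \max_{i} \lambda_{i} - \min_{i} \lambda_{i} - C, \]
where $C$ depends only on $q$, $\beta$ and $N$. So the weights are bounded on sublevel sets, uniformly in $\tau$. Using orthonormal bases and Lemma~\ref{lem:mu}(c), we see that a minimizer exists.

Two minimizers have a common adapted basis. As functions of the weights in this basis, $\max_{z} \mu_{\tau,z}$ is convex by Lemma~\ref{lem:mu}(b), and $\log \E_{\beta}$ is strictly convex on the hyperplane $\lambda_{0} = 0$. This proves uniqueness.

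Let $\tau_{l} \to \tau$. Along a subsequence, orthonormal adapted bases and weights of $\lambda^{\tau_{l}}$ converge and define a weight function $\lambda$. By \eqref{eq:mu}, the value of $\Phi_{\beta,\tau}$ at a fixed weight function is upper semicontinuous in $\tau$. Hence
\[ \Phi_{\beta,\tau}(\lambda) \leq \liminf \Phi_{\beta,\tau_{l}}(\lambda^{\tau_{l}}) \leq \limsup \Phi_{\beta,\tau_{l}}(\lambda^{\tau}) \leq \Phi_{\beta,\tau}(\lambda^{\tau}). \]
So every such limit is $\lambda^{\tau}$, and $s_{\beta}(\lambda^{\tau_{l}}) \to s_{\beta}(\lambda^{\tau})$.

(b) Write $\lambda = \lambda^{\tau}$. The group $\Gamma$ acts on forms, valuations and weight functions, and it preserves $\Phi_{\beta,\tau}$. By uniqueness it fixes $\lambda$, so $\mu \coloneqq \mu_{\tau,z}(\lambda)$ does not depend on $z$. Choose a valuation attaining \eqref{eq:mu} at one point of $Z$, and for each $z$ let $v_{z}$ be a conjugate of it through $z$. Then $A_{\tau}(v_{z})$ has a common value $A$, and
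\[ \lambda \leq \lambda' \coloneqq \mu - A + \min_{z} v_{z}/q. \]
We have $\mu_{\tau,z}(\lambda') \leq \mu$ for all $z$, and $\E_{\beta}(\lambda') \leq \E_{\beta}(\lambda)$ with equality only if $\lambda' = \lambda$. By minimality $\lambda' = \lambda$. Evaluating at $f_{0} = 1$ gives $\mu = A$.

(c) By (b), $\lambda(x_{0}f) = \lambda(f)$, so $\lambda$ comes from a filtration of the polynomials on $\A^{N}$ of degree at most $q^{2}$. This filtration and the filtration by degree are $\Gamma$-stable, hence defined over the fixed field of $\Gamma$. Choose polynomials over that field which form a basis adapted to both, and homogenize each in its own degree. The products $x_{0}^{l}g$ of degree at most $q^{2}$, with $g$ among the resulting forms, are a basis adapted to $\lambda$ and fixed by $\Gamma$. For this basis the set $P = P_{z}$ does not depend on $z \in Z$.

Perturb the weights to $\lambda_{i} + \varepsilon \zeta_{i}$ with $\varepsilon > 0$. By Lemma~\ref{lem:mu}(b), the first term of $\Phi_{\beta,\tau}$ grows by at most $\varepsilon \max_{\pi \in P} \langle \pi, \zeta \rangle$. The second changes by $-\varepsilon \langle p, \zeta \rangle$ to first order. Thus $\langle p, \zeta \rangle \leq \max_{\pi \in P} \langle \pi, \zeta \rangle$ for every $\zeta$, which means that $p \in P$. Replacing $\lambda$ by $(1 \pm \varepsilon)\lambda$ shows in the same way that $\langle p, \lambda \rangle = \mu$.

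Put $D = D_{p}$. Then $D + \tau\fb$ is lc along $Z$, and $v_{z}(D) \geq \langle p, \lambda \rangle = A_{\tau}(v_{z})$, so equality holds. Finally, \eqref{eq:tail} gives
\[ \sum_{i} p_{i} \ord_{x_{0}}(f_{i}) = \sum_{l \geq 1} \exp(-\beta l/q) \sum_{\deg f_{i} \leq q^{2} - l} p_{i} = \frac{q}{\beta}\big(1 + o(1)\big). \]
By \eqref{eq:s}, the degree of $D$ on $\A^{N}$ is $s_{\beta}(\lambda) + o(1)$.
\end{proof}

We set $G(\beta) \coloneqq \min_{\lambda} \Phi_{\beta,0}(\lambda)$. The next lemma will bound it from both sides. Part (b) uses a degeneration to initial monomials in the manner of \cite{dFEM}.

\begin{lemma}\label{lem:bounds}
\leavevmode
\begin{enumerate}[(a)]
\item We have $G(\beta) \leq N + \log k + o(1)$.
\item Let $v$ be a valuation whose center $W$ has dimension $w$, and let $\lambda \leq v/q$ be a weight function. Then
\[ A(v) + \log \E_{\beta}(\lambda) \geq w \log (1/\beta) + (N-w)(1-\beta) - o(1). \]
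\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $\lambda = \min_{z} \ord_{z}/q$, so that $\mu_{0,z}(\lambda) \leq A(\ord_{z}) = N$. In each $S_{a}$ the weight $l/q$ occurs at most $k\binom{l+N-1}{N-1}$ times. Hence
\[ \E_{\beta}(\lambda) \leq \frac{\beta}{q^{N+1}} \cdot \frac{k}{(1 - \exp(-\beta/q))\,(1 - \exp(-1/q))^{N}} = k + o(1). \]

(b) Choose homogeneous coordinates $y_{0}, \ldots, y_{N}$ such that the closure $\overline{W}$ misses $\{y_{0} = \cdots = y_{w} = 0\}$. Put $c_{i} = (q^{2}+1)^{i}$, so that the monomials $y^{\alpha}$ of degree at most $q^{2}$ have distinct values of $\langle c, \alpha \rangle$. Choose an adapted basis $(f_{\alpha})$ such that $y^{\alpha}$ is the monomial of $f_{\alpha}$ with the largest value. Write $\alpha' = (\alpha_{w+1}, \ldots, \alpha_{N})$, and define a probability vector by
\[ \pi_{\alpha} = \frac{1}{C} \exp\Big( -\frac{\beta|\alpha| + (1-\beta)|\alpha'|}{q} \Big). \]
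By \eqref{eq:tail} we have $C = (1+o(1))\, q^{N+1}\beta^{-w-1}$, and
\begin{equation}\label{eq:mean}
\sum_{\alpha} \pi_{\alpha}\alpha_{i} = \frac{1}{\exp(1/q) - 1} + o(1) = q - \frac{1}{2} + o(1) \qquad \text{for } i > w.
\end{equation}

Let $g_{t}$ be the automorphism $y_{i} \mapsto t^{c_{i}}y_{i}$ of $\P^{N}$, and regard $D_{\pi}$ as a divisor on $\P^{N}$. As $t \to 0$, the divisor $g_{t}(\dv f_{\alpha})$ tends to $\dv y^{\alpha}$. By \eqref{eq:mean}, the limit of $g_{t}(D_{\pi})$ is klt at the point $y_{\ast} = (1 : \cdots : 1 : 0 : \cdots : 0)$ with $w+1$ nonzero entries.

By the choice of coordinates, the affine cone over $\overline{W}$ contains a point with $y_{i} = t^{-c_{i}}$ for $i \leq w$. Its other coordinates are bounded by a constant times $|t|^{-c_{w}}$, so its image under $g_{t}$ tends to $y_{\ast}$. By semicontinuity, $D_{\pi}$ is klt at some point of $\overline{W}$, and hence at a general point of $W$. Therefore $\langle \pi, \lambda \rangle \leq v(D_{\pi}) \leq A(v)$. Jensen's inequality and \eqref{eq:mean} now give
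\begin{align*}
\log \E_{\beta}(\lambda) &= \log \frac{\beta C}{q^{N+1}} + \log \sum_{\alpha} \pi_{\alpha} \exp\Big( \frac{(1-\beta)|\alpha'|}{q} - \lambda(f_{\alpha}) \Big) \\
&\geq w\log(1/\beta) + (1-\beta)(N-w) - A(v) - o(1). \qedhere
\end{align*}
\end{proof}

\section{The centers of a minimizer}

Let $\lambda = \lambda^{\tau}$ and $v_{z}$ be as in Proposition~\ref{prop:minimizer}, and let $W_{z}$ be the center of $v_{z}$. The $W_{z}$ are conjugate under $\Gamma$. So they have a common dimension $w$ and a common degree $\delta$, and either all or none of them lie in $V$. If $w \geq 1$, then one choice of $I$, $\phi_{l}$ and $\omega_{l}$ in Lemma~\ref{lem:bezout} serves for all of them, because $\Gamma$ fixes the $\phi_{l}$.

\begin{proposition}\label{prop:center}
Suppose that $w \geq 1$ and $s_{\beta}(\lambda^{\tau}) \leq |\bd| + N$. Put $\tau' = 0$ if the centers lie in $V$, and $\tau' = \tau$ if they do not. Then
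\[ \frac{w}{\beta} \leq |\omega| - \tau' + o(1). \]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:minimizer}(c) and Lemma~\ref{lem:nadel}(a), we have $\delta \leq (2|\bd|+N)^{N}$ for large $q$. In particular $\delta = O(1)$.

Each $v_{z}$ is monomial on a smooth birational model $Y_{z}$ of $\A^{N}$, with respect to a simple normal crossing divisor containing the exceptional locus. Its center on $Y_{z}$ is a stratum $T_{z}$ which dominates $W_{z}$. (If $v_{z}$ is trivial, then $T_{z} = Y_{z} = \A^{N}$.) Fix a countable algebraically closed field $K_{0}$ over which these varieties and divisors, the $F_{i}$, and the points of $Z$ are defined. Let $(x_{z})_{z \in Z}$ be a generic point of $\prod_{z} W_{z}$. Since $z \in W_{z}$, the differentials $dF_{i}$ are independent at $x_{z}$.

\smallskip
\noindent\textit{Step 1: moving the points.} We claim that every weight function $\lambda'$ satisfies
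\begin{equation}\label{eq:moved}
\max_{z} \mu_{\tau, x_{z}}(\lambda') + \log \E_{\beta}(\lambda') \geq \Phi_{\beta,\tau}(\lambda).
\end{equation}
Choose $\theta_{l} \in \Aut(\C/K_{0})$ such that $\theta_{l}(x_{z}) \to z$ for all $z$. The left side does not change if $\theta_{l}$ is applied to both $\lambda'$ and the $x_{z}$. The conjugates $\theta_{l}\lambda'$ all have the same list of weights, and along a subsequence their orthonormal adapted bases converge. By Lemma~\ref{lem:mu}(c), the value of $\Phi_{\beta,\tau}$ at the limit is at most the left side of \eqref{eq:moved}. This proves the claim.

\smallskip
\noindent\textit{Step 2: initial terms.} Choose a generic point $\tilde{x}_{z} \in T_{z}$ over $x_{z}$. The functions $t_{l} = \phi_{l} - \phi_{l}(x_{z})$ are local coordinates on $W_{z}$ at $x_{z}$, and $T_{z} \to W_{z}$ is smooth at $\tilde{x}_{z}$. So they extend to local coordinates $(t_{1}, \ldots, t_{w}, y_{1}, \ldots, y_{N-w})$ on $Y_{z}$ at $\tilde{x}_{z}$, where the $y_{i}$ include equations for the divisors through $T_{z}$. The valuation $v_{z}$ is monomial in these coordinates:
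\[ v_{z}(t^{\gamma}y^{\alpha}) = \langle \xi_{z}, \alpha \rangle \qquad \text{for some } \xi_{z} \in \R_{\geq 0}^{N-w}. \]
In the expansion of a polynomial $g$ at $\tilde{x}_{z}$, the terms of value zero make up the restriction of $g$ to $T_{z}$. This is a series in $t$ alone, namely the expansion of $g|_{W_{z}}$ at $x_{z}$.

Order the exponents $\gamma \in \N^{w}$ by $\langle \omega, \gamma \rangle$, breaking ties lexicographically, and fix an ordering of $Z$. Order the triples $(z, \gamma, \alpha)$ by comparing in turn
\[ \langle \xi_{z}, \alpha \rangle, \qquad \gamma, \qquad z, \qquad \alpha \text{ (lexicographically)}. \]
For fixed $z$ this is a monomial order, so the triples are well-ordered. For $f \neq 0$, let $\ini(f)$ be the least triple such that $t^{\gamma}y^{\alpha}$ occurs in the expansion of $f$ at $\tilde{x}_{z}$. (Compare the multipoint Okounkov bodies of \cite{Trusiani}.) If $\ini(f) = (z,\gamma,\alpha)$, then $\min_{z'} v_{z'}(f) = \langle \xi_{z}, \alpha \rangle$, and we put $\chi(f) = \langle \omega, \gamma \rangle$.

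By Gaussian elimination, $\ini$ takes exactly $\dim S_{a}$ values on $S_{a}$. Choose a basis $(f_{i})$ whose members of each degree have distinct initial terms. It is adapted to $\lambda$.

\smallskip
\noindent\textit{Step 3: the first variation.} Let $v_{z}^{\varepsilon}$ be the monomial valuation with $v_{z}^{\varepsilon}(t^{\gamma}y^{\alpha}) = \langle \xi_{z}, \alpha \rangle + \varepsilon \langle \omega, \gamma \rangle$. Its center is $x_{z}$, and $A(v_{z}^{\varepsilon}) = A(v_{z}) + \varepsilon|\omega|$. For small $\varepsilon > 0$ we have
\[ v_{z}^{\varepsilon}(f_{i}) \geq q\lambda_{i} + \varepsilon\chi(f_{i}) \qquad \text{for all $i$ and $z$}. \]

If $W_{z} \subset V$, then $\fb_{x_{z}} = \fb$ and $v_{z}^{\varepsilon}(\fb) \geq v_{z}(\fb)$. If $W_{z} \not\subset V$, then $v_{z}(\fb) = 0$, and we claim that $v_{z}^{\varepsilon}(\fb_{x_{z}}) \geq \varepsilon$ for small $\varepsilon$. Indeed, by Lemma~\ref{lem:bezout}(a), the restriction of $F_{i} - F_{i}(x_{z})$ to $W_{z}$ is a series without constant term in those $t_{l}$ with $\omega_{l} \geq d_{i}$. The other terms of $F_{i} - F_{i}(x_{z})$ have value at least the smallest positive entry of $\xi_{z}$. In both cases,
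\[ A_{\tau,x_{z}}(v_{z}^{\varepsilon}) \leq A_{\tau}(v_{z}) + \varepsilon(|\omega| - \tau'). \]

Let $\lambda'$ have weights $\lambda_{i} + \varepsilon\chi(f_{i})/q$ in our basis. Then $\mu_{\tau,x_{z}}(\lambda') \leq A_{\tau,x_{z}}(v_{z}^{\varepsilon})$. Substitute this into \eqref{eq:moved}, use Proposition~\ref{prop:minimizer}(b), and compare terms of first order in $\varepsilon$. We obtain
\begin{equation}\label{eq:variation}
\frac{1}{q}\sum_{i} p_{i}\chi(f_{i}) \leq |\omega| - \tau'.
\end{equation}

\smallskip
\noindent\textit{Step 4: multiplying initial terms.} Fix $z$, and let $Z' = \{ z' \in Z \mid W_{z'} = W_{z} \}$. For $z' \in Z'$ and a polynomial $g$ not vanishing identically on $W_{z}$, let $\gamma_{z'}(g)$ be the least exponent in the expansion of $g|_{W_{z}}$ at $x_{z'}$. Call such a $g$ \textit{admissible} if it vanishes on $W_{z'}$ for all $z' \notin Z'$, and $\gamma_{z'}(g) \geq \gamma_{z}(g)$ for all $z' \in Z'$. For admissible $g$,
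\begin{equation}\label{eq:mult}
\ini(f) = (z, \gamma, \alpha) \quad \Longrightarrow \quad \ini(fg) = (z, \gamma + \gamma_{z}(g), \alpha).
\end{equation}
Indeed, multiplication by $g$ strictly raises $v_{z'}$ for $z' \notin Z'$. For $z' \in Z'$ it adds $\gamma_{z'}(g)$ to the $t$-exponent of the least term at $\tilde{x}_{z'}$, and it does not change the $y$-exponent.

\begin{claim}
There is a constant $C = O(1)$ with the following property. For each integer $h > C$ there is a finite set $B \subset \N^{w}$ with $\rho(B) \geq h - C$, such that every element of $B + \{0,1\}^{w}$ equals $\gamma_{z}(g)$ for some admissible $g$ of degree at most $h$.
\end{claim}

Let $h_{0} > \delta$, and let $R$ be the space of restrictions to $W_{z}$ of polynomials of degree at most $h_{0}$. A general linear function on $W_{z}$ has degree $\delta$ over the field generated by $w$ other general linear functions. Hence
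\[ \dim R \geq \delta \binom{h_{0} - \delta + w}{w} \geq \frac{\delta (h_{0}-\delta)^{w}}{w!}. \]
For $z' \in Z'$ put
\[ B_{z'} = \{ \gamma_{z'}(g) \mid 0 \neq g \in R, \ \gamma_{z''}(g) \geq \gamma_{z'}(g) \text{ for all } z'' \in Z' \}. \]
Gaussian elimination shows that $\sum_{z'} \# B_{z'} \geq \dim R$. Permuting the points $x_{z'}$ with $z' \in Z'$ gives another generic point of the product of the centers. So each such permutation is induced by an element of $\Aut(\C/K_{0})$, and the sets $B_{z'}$ all equal one set $B$. Lemma~\ref{lem:bezout}(b) gives $\# Z' \leq \delta \omega_{1} \cdots \omega_{w}$, and therefore $\rho(B) \geq h_{0} - \delta$.

The centers have the same dimension, and each is cut out as a set by polynomials of degree at most $\delta$ over $K_{0}$. So there is a polynomial $g_{0}$ over $K_{0}$ of degree at most $k\delta$ which vanishes on every center other than $W_{z}$, but not on $W_{z}$. By genericity it is nonzero at each $x_{z'}$ with $z' \in Z'$. Next put
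\[ \psi_{l} = \prod_{z' \in Z'} \big(\phi_{l} - \phi_{l}(x_{z'})\big). \]
The numbers $\phi_{l}(x_{z'})$ are distinct, so $\gamma_{z'}(\psi_{l})$ is the $l$-th unit vector for each $z' \in Z'$. Multiply the polynomials which define $B_{z}$ by $g_{0}$ and by products of distinct $\psi_{l}$. This gives admissible polynomials of degree at most $h_{0} + k\delta + Nkd_{r}$ which realize all of $B + \{0,1\}^{w}$. The Claim follows with $C = (k+1)\delta + Nkd_{r}$.

\smallskip
\noindent\textit{Step 5: counting.} For every $a \geq 0$ and every pair $\kappa = (z,\alpha)$, let
\[ L_{a,\kappa} = \{ \gamma \mid (z,\gamma,\alpha) = \ini(f) \text{ for some } f \in S_{a} \}, \qquad \rho_{a,\kappa} = \rho(L_{a,\kappa}). \]
If $L_{a,\kappa}$ is nonempty, then \eqref{eq:mult}, the Claim and Lemma~\ref{lem:lattice} give $\rho_{a+h,\kappa} \geq \rho_{a,\kappa} + h - C$. So in all cases
\begin{equation}\label{eq:growth}
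\rho_{a+h,\kappa}^{w+1} \geq \rho_{a,\kappa}^{w+1} + (w+1)(h-C)\rho_{a,\kappa}^{w}.
\end{equation}
For $l \in \{w, w+1\}$ define
\[ Q_{l} = \sum_{a \geq 0} \ \sum_{\kappa = (z,\alpha)} \exp\Big( -\frac{\beta a + \langle \xi_{z}, \alpha \rangle}{q} \Big) \rho_{a,\kappa}^{l}. \]
Since $\sum_{\kappa} \# L_{a,\kappa} = \dim S_{a}$, these sums converge, and by \eqref{eq:tail} the terms with $a > q^{2}$ contribute $o(1)$. The term with $a = 0$ shows that $Q_{w} \geq 1$. Summing \eqref{eq:growth} gives
\[ \big(\exp(\beta h/q) - 1\big) Q_{w+1} \geq (w+1)(h-C)\,Q_{w}. \]
Take $h = \lfloor \sqrt{q} \rfloor$. The second inequality of Lemma~\ref{lem:lattice}, applied to each nonempty $L_{a,\kappa}$ with $a \leq q^{2}$, yields
\[ \sum_{i} p_{i}\chi(f_{i}) \geq \frac{w}{w+1} \cdot \frac{Q_{w+1}}{Q_{w}} - O(1) \geq \frac{wq}{\beta}\big(1 - o(1)\big). \]
Together with \eqref{eq:variation}, this proves the proposition.
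\end{proof}

\section{Proof of Theorem~\ref{thm:points}}

Assume that $Z$ fails to impose independent conditions on forms of degree $m$. Let $e_{1}, \ldots, e_{r}$ and $u$ be as in \eqref{eq:e}, and put $e_{i} = 1$ for $r < i \leq N$. Then
\[ \sigma \coloneqq e_{1} + \cdots + e_{N} = m + N + 1 \leq |\bd| + N. \]
We compare $G(\beta)$ with a function modeled on a complete intersection of type $(e_{1}, \ldots, e_{N})$:
\[ G^{\ast}(\beta) = \sum_{i=1}^{N} g(e_{i}, \beta), \qquad g(x,\beta) = \begin{cases} \log x + 1 - \beta x & \text{if } \beta x \leq 1, \\ \log(1/\beta) & \text{if } \beta x \geq 1. \end{cases} \]
This function is differentiable, with derivative $-s^{\ast}(\beta)$, where
\[ s^{\ast}(\beta) = \sum_{i=1}^{N} \min(e_{i}, 1/\beta) \leq \sigma. \]
For $\beta \leq 1$ we have $g(x,\beta) \leq \log(1/\beta)$ and $g(1,\beta) = 1-\beta$. At most $r-u+1$ of the $e_{i}$ exceed $1$, so
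\begin{equation}\label{eq:model}
G^{\ast}(\beta) \leq w\log(1/\beta) + (N-w)(1-\beta) \qquad \text{for } r-u+1 \leq w \leq N.
\end{equation}

\begin{lemma}\label{lem:dichotomy}
Fix $0 < \eta < 1$ and $0 < \beta_{0} < \beta_{1} < 1$. If $q$ is large enough, then every $\beta \in [\beta_{0}, \beta_{1}]$ satisfies
\[ G(\beta) \geq G^{\ast}(\beta) - \eta \qquad \text{or} \qquad s_{\beta}(\lambda^{0}) \geq s^{\ast}(\beta) - \eta, \]
where $\lambda^{0}$ is the minimizer of $\Phi_{\beta,0}$.
\end{lemma}

\begin{proof}
Suppose that the second inequality fails. Put
\[ \tau_{1} = \sum_{i=u+1}^{r} \max(d_{i} - 1/\beta, \, 0) + \frac{\eta}{2}. \]
Then $\tau_{1} \leq |\bd| - 1$. Since $e_{i} = d_{i}$ for $u < i \leq r$, we also have $s^{\ast}(\beta) + \tau_{1} \leq \sigma + \eta/2$.

Consider any $\tau \in [0,\tau_{1}]$ such that
\begin{equation}\label{eq:small}
s_{\beta}(\lambda^{\tau}) < s^{\ast}(\beta) - \eta,
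\end{equation}
and use the notation of \S 4 for $\lambda^{\tau}$. We claim that the centers $W_{z}$ do not lie in $V$. Suppose that they do. If $w \geq 1$, then $I$ is empty and $|\omega| = w$, so Proposition~\ref{prop:center} gives $w/\beta_{1} \leq w + o(1)$. This is false for large $q$. Hence $W_{z} = \{z\}$ for all $z$. The boundary $D + \tau\fb$ of Proposition~\ref{prop:minimizer}(c) has degree at most
\[ s^{\ast}(\beta) - \eta + \tau_{1} + o(1) < \sigma. \]
By Lemma~\ref{lem:nadel}(b), $Z$ imposes independent conditions on forms of degree $\sigma - N - 1 = m$. This contradiction proves the claim.

It follows that $A_{\tau}(v_{z}) = A(v_{z})$, and so
\[ \Phi_{\beta,0}(\lambda^{\tau}) \leq A(v_{z}) + \log \E_{\beta}(\lambda^{\tau}) = \Phi_{\beta,\tau}(\lambda^{\tau}) \leq \Phi_{\beta,\tau}(\lambda^{0}) \leq \Phi_{\beta,0}(\lambda^{0}). \]
By uniqueness of the minimizer, \eqref{eq:small} therefore implies
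\begin{equation}\label{eq:same}
\lambda^{\tau} = \lambda^{0} \qquad \text{and} \qquad G(\beta) = A(v_{z}) + \log \E_{\beta}(\lambda^{\tau}).
\end{equation}
Thus the continuous function $\tau \mapsto s_{\beta}(\lambda^{\tau})$ on $[0,\tau_{1}]$ starts below $s^{\ast}(\beta) - \eta$, and it takes no value below $s^{\ast}(\beta) - \eta$ except its initial one. It must be constant. In particular, \eqref{eq:small} and its consequences hold for $\tau = \tau_{1}$.

Take $\tau = \tau_{1}$. The centers meet $V$ but do not lie in it, so $w \geq 1$. Proposition~\ref{prop:center} gives
\[ \tau_{1} \leq \sum_{l=1}^{w} (\omega_{l} - 1/\beta) + o(1) \leq \sum_{i \in I} \max(d_{i} - 1/\beta, \, 0) + o(1). \]
Since $d_{u+1}, \ldots, d_{r}$ are the $r-u$ largest degrees, the definition of $\tau_{1}$ forces $\# I > r-u$ for large $q$. Hence $w \geq r-u+1$. Now \eqref{eq:same}, Lemma~\ref{lem:bounds}(b) and \eqref{eq:model} give $G(\beta) \geq G^{\ast}(\beta) - o(1)$.
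\end{proof}

We can now finish the proof. Fix $0 < \eta < 1$. Choose $\beta_{1} < 1$ so close to $1$ that
\[ N\log(1/\beta_{1}) \leq N(1-\beta_{1}) + \eta/2, \]
choose $0 < \beta_{0} < \min(\beta_{1}, 1/d_{r}, \eta/\sigma)$, and let $q$ be large. Apply Proposition~\ref{prop:minimizer}(b) with $\tau = 0$ and Lemma~\ref{lem:bounds}(b). Since $\log(1/\beta_{1}) \geq 1 - \beta_{1}$, they give $G(\beta_{1}) \geq N(1-\beta_{1}) - o(1)$. By \eqref{eq:model} with $w = N$, it follows that
\begin{equation}\label{eq:end}
G(\beta_{1}) \geq G^{\ast}(\beta_{1}) - \eta.
\end{equation}

The function $G$ is continuous on $[\beta_{0}, \beta_{1}]$, because \eqref{eq:s} bounds the derivatives of the functions $\beta \mapsto \Phi_{\beta,0}(\lambda)$ independently of $\lambda$. Let $\beta$ be a point of this interval at which
\[ \Delta(\beta) \coloneqq G(\beta) - G^{\ast}(\beta) - 2\eta\beta \]
is smallest. We claim that $G(\beta) \geq G^{\ast}(\beta) - \eta$. If not, then $\beta < \beta_{1}$ by \eqref{eq:end}, and Lemma~\ref{lem:dichotomy} shows that the minimizer $\lambda^{0}$ of $\Phi_{\beta,0}$ satisfies $s_{\beta}(\lambda^{0}) \geq s^{\ast}(\beta) - \eta$. With $\lambda^{0}$ held fixed, the function
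\[ \beta' \longmapsto \Phi_{\beta',0}(\lambda^{0}) - G^{\ast}(\beta') - 2\eta\beta' \]
bounds $\Delta$ from above and agrees with it at $\beta$. Its derivative there is $-s_{\beta}(\lambda^{0}) + s^{\ast}(\beta) - 2\eta < 0$. This contradicts the choice of $\beta$ and proves the claim.

Consequently $\Delta(\beta_{0}) \geq \Delta(\beta) \geq -3\eta$. Since $\beta_{0}e_{i} < 1$ for all $i$, Lemma~\ref{lem:bounds}(a) gives
\[ N + \log k + o(1) \geq G(\beta_{0}) \geq G^{\ast}(\beta_{0}) - 3\eta = N + \log M_{j}(\bd) - \beta_{0}\sigma - 3\eta. \]
Letting $q \to \infty$, we find $\log k \geq \log M_{j}(\bd) - 4\eta$. As $\eta$ was arbitrary, $k \geq M_{j}(\bd)$. \qed

\end{document}
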